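# Carmichael numbers in short intervals, Erdős's conjecture, and large Miller–Rabin witnesses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for large $X$ and $X^{1/2+\varepsilon}\le H\le X$, the interval $(X,X+H]$ contains at least $HX^{-\varepsilon}$ Carmichael numbers. They can be taken to be strong pseudoprimes to any fixed finite set of bases. In particular, there are $X^{1-o(1)}$ Carmichael numbers up to $X$, as Erdős conjectured in 1956. The proof uses the recent theorems on the quasi-Riemann hypothesis and on smooth shifted primes. Using only classical inputs, we also show that the least Miller–Rabin witness of a composite $n$ is infinitely often at least $(\log n)^{1-o(1)}$. The second proof adapts Wright's device of prescribing character values on the available primes before multiplying them.

## 1. Introduction

By Korselt's criterion, a composite $n$ is a Carmichael number if and only if it is squarefree and $p-1\mid n-1$ for every prime $p\mid n$. Let $C(X)$ count the Carmichael numbers up to $X$.

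Let $n$ be odd and composite, and write $n-1=2^su$ with $u$ odd. Then $n$ is a *strong pseudoprime* to base $b$ if $b^u\equiv1\pmod n$, or $b^{2^ju}\equiv-1\pmod n$ for some $0\le j<s$. Otherwise $b$ is a *witness* for $n$. Let $w(n)$ be the least positive witness. We write $\log_k$ for the $k$-fold iterated logarithm.

### Previous results

**Counting.** Erdős [Er] conjectured that $C(X)=X^{1-o(1)}$. This is Erdős Problem 1057, listed as open in [AB]. The weaker conjecture for base 2 pseudoprimes (see [Po]) has also remained open.

Alford, Granville and Pomerance [AGP1] proved $C(X)>X^{2/7}$ for large $X$. Harman [Ha] raised the exponent above $1/3$, and Lichtman [Li] raised it to $0.3389$. These exponents are products of two factors. One measures the supply of primes $p$ with $p-1$ smooth, and the other is a level of distribution for primes in progressions. The recent work [O2] brings the first factor arbitrarily close to 1. The second is $0.4736$ in [Ha], and the generalized Riemann hypothesis (GRH) supplies only level $1/2$. Wright [W2] obtained Erdős's exponent assuming a very strong conjecture on the least prime in a progression.

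**Short intervals.** Answering a question from [AGP1], Larsen [L1] showed that $(X,X+H]$ contains Carmichael numbers for large $X$ when $H=X/(\log X)^{1/(2+\varepsilon)}$. I know of no earlier result with $H=X^\theta$ for any $\theta<1$.

**Witnesses.** Alford, Granville and Pomerance [AGP2] proved that
$$w(n)>(\log n)^{1/(3\log_3n)}$$
infinitely often, and I know of no later improvement. Heuristics suggest that the maximal order of $w(n)$ is about $\log n\log_2n$ [BH, AGP2]. Bach [Ba] showed that GRH implies $w(n)<2(\log n)^2$.

### New results

**Theorem 1.** Fix $0<\varepsilon<1/2$ and a finite set $\mathcal B$ of positive integers. For all sufficiently large $X$ and all $H$ with $X^{1/2+\varepsilon}\le H\le X$, the interval $(X,X+H]$ contains at least $HX^{-\varepsilon}$ Carmichael numbers that are strong pseudoprimes to every base in $\mathcal B$.

The two extreme values of $H$ give the following.

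**Corollary.**

1. Erdős's conjecture holds: $C(X)=X^{1-o(1)}$. The same estimate holds for the number of pseudoprimes, and of strong pseudoprimes, to any fixed base.
2. Consecutive Carmichael numbers $n<n'$ satisfy $n'-n\ll_\varepsilon n^{1/2+\varepsilon}$.

**Theorem 2.** There is an absolute constant $C_0$ such that, for every sufficiently large $X$, some Carmichael number $n\le X$ satisfies
$$w(n)>\frac{\log X}{(\log_2X)^{C_0\log_4X}}.$$
In particular, $w(n)\ge(\log n)^{1-o(1)}$ for infinitely many $n$.

Theorem 2 reaches the predicted exponent 1, whereas the exponent in [AGP2] tends to 0. It does not reach the finer prediction $\log n\log_2n$.

### Inputs

Theorem 1 uses two theorems from 2026 preprints, which I quote and do not reprove. Theorem 2 uses neither of them.

**Theorem A** (quasi-Riemann hypothesis, [O1]). No Dirichlet $L$-function, including $\zeta(s)$, has a zero with $\operatorname{Re}s>7/8$.

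**Theorem B** ([O2, Theorem 1.2]). For each fixed $0<\beta<1/4$, as $x\to\infty$, there are at least $x^{1-o(1)}$ primes $p\in(2x,5x]$ such that $p-1$ has no prime factor exceeding $x^\beta$.

### The method

The construction of [AGP1] multiplies primes $dk+1$, where $k$ is fixed and $d\mid L$. To put Carmichael numbers in a given residue class, Wright [W1] keeps only those primes that are quadratic residues modulo $L$. This restriction has two properties.

- It is affordable, because $\sum_{d\mid L}2^{-\omega(L/d)}=(3/2)^{\omega(L)}$ is still large. Here $\omega$ counts prime factors.
- A power of any surviving prime lies in the target class. So one need not identify the subgroup in which the products equidistribute, which is supplied by Baker–Schmidt [BS] and Matomäki [Ma].

For Theorem 2 we use Wright's count directly, together with quadratic reciprocity.

For Theorem 1 we drop the common factor $k$, which is what makes the level of distribution enter the exponent. We return to Erdős's original modulus, the least common multiple of the numbers $p-1$. Its unit group has far too large an exponent for general zero-sum theorems to apply. We therefore impose a restriction, resembling Wright's for quadratic characters, on every character that obstructs equidistribution. Theorem A shows that making all of these constant costs only a factor $x^{o(1)}$. A fixed power of any surviving prime then agrees with the target class on all of them.

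Other ideas are also borrowed. Larsen [L1, L2] used Fourier analysis of subset products to construct Carmichael numbers. Lemma 6 is the Halász–Montgomery large values argument. The combination of pointwise and mean value bounds in §3.4 is familiar from work on smooth numbers in short intervals, such as [So].

## 2. A criterion for strong pseudoprimes

Let $\nu$ denote the 2-adic valuation. The following lemma is standard.

**Lemma 3.** Let $n$ be a Carmichael number and let $(b,n)=1$. If $\nu(\operatorname{ord}_pb)$ is the same for all primes $p\mid n$, then $n$ is a strong pseudoprime to base $b$. This holds in particular if all $p\mid n$ are $3\bmod4$ and have the same Legendre symbol $(b/p)$.

*Proof.* Let $e$ be the common valuation, and write $n-1=2^su$ with $u$ odd. Since $\operatorname{ord}_pb\mid n-1$, we have $e\le s$, and $b^u$ has order exactly $2^e$ modulo each $p\mid n$. If $e=0$, then $b^u\equiv1\pmod n$. Otherwise $b^{2^{e-1}u}\equiv-1\pmod n$.

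For $p\equiv3\pmod4$, the valuation is 0 if $(b/p)=1$ and is 1 if $(b/p)=-1$. ∎

## 3. Products of primes from an arbitrary dense set

**Proposition 4.** Fix $0<\varepsilon<1/2$. Put $\delta=\varepsilon/100$ and $x=(\log X)^{1/\delta}$. Suppose that, as $X\to\infty$, we are given

- a positive integer $M\le X^{o(1)}$, and
- a set $\mathcal P_0$ of at least $x^{1-o(1)}$ primes in $(2x,5x]$, none dividing $M$.

Then, for large $X$ and all $X^{1/2+\varepsilon}\le H\le X$, the interval $(X,X+H]$ contains at least $HX^{-\varepsilon}$ squarefree integers $n\equiv1\pmod M$ whose prime factors all lie in $\mathcal P_0$.

Throughout this section $X$ is large, and all estimates are uniform in $H$. Characters are taken modulo $M$, and $\chi_0$ is the principal character. For nonempty $\mathcal P\subseteq\mathcal P_0$ and real $\tau$, put
$$F_{\mathcal P}(\chi,\tau)=\frac1{|\mathcal P|}\sum_{p\in\mathcal P}\chi(p)p^{i\tau}.$$

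### 3.1. Large values are rare

**Lemma 5.** For every $\chi$ and every real $\tau$,
$$\sum_{n\ge1}\Lambda(n)\chi(n)n^{i\tau}e^{-n/x}\ll \mathbf 1_{\chi=\chi_0}\,xe^{-|\tau|}+x^{9/10}\log\big(M(|\tau|+2)\big).$$

*Proof.* The sum equals
$$-\frac1{2\pi i}\int_{(2)}\frac{L'}{L}(s-i\tau,\chi)\,\Gamma(s)x^s\,ds.$$
For $z=\sigma+iu$ with $9/10\le\sigma\le2$, we have
$$\frac{L'}L(z,\chi)=-\frac{\mathbf 1_{\chi=\chi_0}}{z-1}+\sum_{|\operatorname{Im}\rho-u|<1}\frac1{z-\rho}+O\big(\log(M(|u|+2))\big).$$
The sum runs over nontrivial zeros of the associated primitive $L$-function and has $O(\log(M(|u|+2)))$ terms [Da, Chapters 15–16]. The Euler factors at primes dividing $M$ contribute $O(\log M)$, which is included in the error term. By Theorem A, every $|z-\rho|$ is at least $1/40$.

Move the contour to $\operatorname{Re}s=9/10$. The only possible pole is at $s=1+i\tau$, when $\chi=\chi_0$. It contributes $\Gamma(1+i\tau)x^{1+i\tau}\ll xe^{-|\tau|}$. By the exponential decay of $\Gamma$, the remaining integral is bounded by the second term in the lemma. ∎

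Call a list of pairs $(\chi_j,\tau_j)$ *separated* if, for all $j\ne k$, either $\chi_j\ne\chi_k$ or $|\tau_j-\tau_k|\ge1$.

**Lemma 6.** Let $\mathcal P\subseteq\mathcal P_0$ and $V>0$ satisfy $V^2|\mathcal P|\ge x^{19/20}$. Suppose that $J$ separated pairs satisfy $|\tau_j|\le X$ and $|F_{\mathcal P}(\chi_j,\tau_j)|\ge V$. Then
$$J\ll\frac{x}{V^2|\mathcal P|},$$
with an absolute implied constant.

*Proof.* Choose $c_j$ of modulus 1 with $c_jF_{\mathcal P}(\chi_j,\tau_j)\ge V$. Put $S(n)=\sum_jc_j\chi_j(n)n^{i\tau_j}$, so that $\sum_{p\in\mathcal P}S(p)\ge JV|\mathcal P|$. By Cauchy–Schwarz and positivity,
$$J^2V^2|\mathcal P|\le\sum_{p\in\mathcal P}|S(p)|^2\ll\sum_n\Lambda(n)e^{-n/x}|S(n)|^2.$$
Expand the square and apply Lemma 5. For each $j$, separation gives $\sum_{k:\chi_k=\chi_j}e^{-|\tau_j-\tau_k|}\ll1$. Also $\log(M(2X+2))\ll x^\delta$. Hence
$$J^2V^2|\mathcal P|\ll Jx+J^2x^{9/10+\delta}.$$
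Since $9/10+\delta<19/20$, the last term can be absorbed into the left side. ∎

### 3.2. Prescribing the obstructing characters

For nonempty $\mathcal P\subseteq\mathcal P_0$, let $G(\mathcal P)$ be the group of characters that are constant on $\mathcal P$. Lemma 6, with $V=1$ and all $\tau_j=0$, gives
$$|G(\mathcal P)|\ll x/|\mathcal P|\qquad\text{whenever }|\mathcal P|\ge x^{19/20}.$$

Among the subsets of $\mathcal P_0$ of size at least $x^{19/20}$, fix a set $\mathcal P$ that maximizes $|\mathcal P|^2|G(\mathcal P)|$. Write $G=G(\mathcal P)$, $g=|G|$ and $F=F_{\mathcal P}$. Then $|\mathcal P_0|^2\le|\mathcal P|^2g\ll x|\mathcal P|$, and so
$$|\mathcal P|=x^{1-o(1)},\qquad g=x^{o(1)}.\tag{1}$$
Moreover,
$$\text{if }\chi\notin G,\text{ then }\chi\text{ takes each value on fewer than }\tfrac34|\mathcal P|\text{ primes of }\mathcal P.\tag{2}$$
Indeed, suppose $\chi\notin G$ is constant on a subset $\mathcal P'\subseteq\mathcal P$ with $|\mathcal P'|\ge\frac34|\mathcal P|$. Then $|\mathcal P'|\ge x^{19/20}$ by (1), and $G(\mathcal P')$ contains $G$ as a proper subgroup. So $|\mathcal P'|^2|G(\mathcal P')|\ge\frac98|\mathcal P|^2g$, contradicting maximality.

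### 3.3. No other obstruction remains

Let $p,p'$ be independent uniformly random elements of $\mathcal P$. Put
$$\mu=\mathbb E\log p,\qquad v=\operatorname{Var}(\log p)=\tfrac12\mathbb E(\log p-\log p')^2.$$
We always have $|\log p-\log p'|<1$. With probability at least $1/3$ we have $|p-p'|>|\mathcal P|/4$, and then $|\log p-\log p'|\ge|\mathcal P|/(20x)$. Therefore
$$\mu=\log x+O(1),\qquad x^{-o(1)}\le v\le1.\tag{3}$$

Define $D(\chi,\tau)\ge0$ by
$$D(\chi,\tau)^2=1-|F(\chi,\tau)|^2=\tfrac12\mathbb E\big|\chi(p)p^{i\tau}-\chi(p')p'^{\,i\tau}\big|^2.$$
For complex numbers of modulus 1 we have $|ab-a'b'|\le|a-a'|+|b-b'|$. Minkowski's inequality therefore gives
$$D(\chi\chi',\tau+\tau')\le D(\chi,\tau)+D(\chi',\tau').\tag{4}$$
Since $|e^{i\theta}-1|\asymp|\theta|$ for $|\theta|\le1$, we also have
$$D(\chi_0,\tau)\asymp|\tau|\sqrt v\qquad(|\tau|\le1).\tag{5}$$

Set $T=X^{(1-\varepsilon)/2}$.

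**Lemma 7.** Fix $\eta>0$. If $|\tau|\le T$ and $D(\chi,\tau)\le x^{-\eta}$, then $\chi\in G$ and $|\tau|\le x^{-\eta+o(1)}$.

*Proof.* Let $J=\lceil C_1x/|\mathcal P|\rceil=x^{o(1)}$, where $C_1$ is a large absolute constant. For $0\le j\le J$, (4) gives $D(\chi^j,j\tau)\le Jx^{-\eta}=o(1)$. Thus $|F(\chi^j,j\tau)|\ge1/2$. Also $|j\tau|\le X$.

By Lemma 6, these $J+1$ pairs are not separated. Taking the difference of two indices, we find $1\le j\le J$ with $\chi^j=\chi_0$ and $|j\tau|<1$. By (4) and (5),
$$j|\tau|\sqrt v\ll D(\chi_0,j\tau)\le jx^{-\eta}.$$
So $|\tau|\le x^{-\eta+o(1)}$ by (3). It follows that
$$D(\chi,0)\le D(\chi,\tau)+D(\chi_0,-\tau)\le x^{-\eta+o(1)}.$$

Suppose that $\chi\notin G$. By (2), $\chi(p)\ne\chi(p')$ with probability at least $1/4$. Distinct $j$th roots of unity are at distance at least $4/J$. Hence $D(\chi,0)\gg1/J=x^{-o(1)}$, a contradiction. ∎

### 3.4. The minor arcs

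Let $t$ be a multiple of $g$ nearest to $(\log X)/\mu$. This will be the number of prime factors of $n$. By (1) and (3),
$$t\sim\frac{\log X}{\log x},\qquad t=x^{\delta+o(1)},\qquad|t\mu-\log X|\le x^{o(1)}.\tag{6}$$
Each $\chi\in G$ is constant on $\mathcal P$, and its value there is a $g$th root of unity. Since $g\mid t$,
$$F(\chi,\tau)^t=F(\chi_0,\tau)^t\qquad(\chi\in G).\tag{7}$$
This is the analogue of Wright's passage to a power of a single prime. It makes all the obstructing characters contribute equally, so that they cannot cancel.

Put $\tau_0=t^{-2/5}$. The *major arcs* are the pairs $(\chi,\tau)$ with $\chi\in G$ and $|\tau|\le\tau_0$. Let $\mathfrak m$ be the set of all other pairs with $|\tau|\le T$. Integration over a set of pairs means summation over $\chi$ and Lebesgue integration over $\tau$.

**Lemma 8.** We have $\displaystyle\int_{\mathfrak m}|F|^{t-2}\ll1/x$.

*Proof.* Apply Lemma 7 with $\eta=9\delta/20$. Since $\tau_0=x^{-8\delta/20+o(1)}$, every pair in $\mathfrak m$ has $D>x^{-9\delta/20}$. Thus, on $\mathfrak m$,
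$$|F|^{t-2}\le\exp\!\big(-\tfrac12(t-2)x^{-9\delta/10}\big)\le\exp(-x^{\delta/20}).$$

First consider the part of $\mathfrak m$ where $|F|\ge x^{-1/50}$. Lemma 6 applies with $V=x^{-1/50}$, so a maximal separated subset of this part has $O(x^{1/20})$ elements. Every pair in this part lies within distance 1 of such an element with the same character. The part therefore has measure $O(x^{1/20})$, and it contributes $O(1/x)$.

For the rest of $\mathfrak m$, put $r=\lceil\log T/\log x\rceil=(1-\varepsilon+o(1))t/2$. By unique factorization,
$$F(\chi,\tau)^r=|\mathcal P|^{-r}\sum_{n\le(5x)^r}a_n\chi(n)n^{i\tau},\qquad0\le a_n\le r!,\qquad\sum_na_n=|\mathcal P|^r.$$
The mean value theorem for Dirichlet polynomials [IK, Theorem 9.1] states that
$$\int_{-T}^T\Big|\sum_{n\le N}b_nn^{i\tau}\Big|^2d\tau\ll(T+N)\sum_{n\le N}|b_n|^2.$$
Since $T\le x^r$ and $r\le t/2$, it gives, for every $\chi$,
$$\int_{-T}^T|F(\chi,\tau)|^{2r}d\tau\ll\frac{(5x)^r\,r!}{|\mathcal P|^r}\le\Big(\frac{5xr}{|\mathcal P|}\Big)^r=x^{(\delta+o(1))r}\le X^\delta.$$
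Now $t-2-2r=(\varepsilon+o(1))t$. So the pairs with $|F|<x^{-1/50}$ contribute
$$\ll M\,x^{-(t-2-2r)/50}X^\delta=X^{-\varepsilon/50+\delta+o(1)}=X^{-\delta+o(1)}\ll1/x.\qquad∎$$

### 3.5. Proof of Proposition 4

Fix a smooth function $\psi\ge0$, compactly supported in $(0,1)$, with $\int\psi=1$. Write $\widehat\psi(\xi)=\int\psi(u)e^{-i\xi u}du$, so that $|\widehat\psi|\le1$. Put
$$\Delta=\log(1+H/X)\asymp H/X,\qquad A=\frac{\Delta}{2\pi\varphi(M)},$$
and
$$f(n)=\mathbf 1_{n\equiv1\ (\mathrm{mod}\ M)}\,\psi\Big(\frac{\log(n/X)}\Delta\Big).$$
Then $f$ is bounded, nonnegative and supported in $(X,X+H]$. Orthogonality and Fourier inversion give
$$f(n)=A\sum_\chi\int_{\mathbb R}\widehat\psi(\Delta\tau)X^{-i\tau}\chi(n)n^{i\tau}\,d\tau.\tag{8}$$
Since $\Delta T\gg X^{\varepsilon/2}$ and $\widehat\psi$ decays faster than any power,
$$\sum_\chi\int_{|\tau|>T}|\widehat\psi(\Delta\tau)|\,d\tau\ll_\varepsilon1/x.\tag{9}$$

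**The main term.** Choose $p_1,\dots,p_t$ independently and uniformly from $\mathcal P$. By (7), (8), (9) and Lemma 8,
$$\mathbb Ef(p_1\cdots p_t)=Ag\int_{-\tau_0}^{\tau_0}\widehat\psi(\Delta\tau)X^{-i\tau}F(\chi_0,\tau)^t\,d\tau+O(A/x).$$
Uniformly for $|\tau|\le\tau_0$ we have $\widehat\psi(\Delta\tau)=1+o(1)$. In the same range, Taylor expansion and (6) give
$$X^{-i\tau}F(\chi_0,\tau)^t=\exp\!\Big(i\tau(t\mu-\log X)-\tfrac12tv\tau^2+O(t|\tau|^3)\Big)=(1+o(1))e^{-tv\tau^2/2}.$$
By (3), $tv\tau_0^2=vt^{1/5}\to\infty$. Hence, using $v\le1$ and $\sqrt t=o(x)$,
$$\mathbb Ef(p_1\cdots p_t)=(1+o(1))Ag\sqrt{\frac{2\pi}{tv}}\ge\frac{2Ag}{\sqrt t}.\tag{10}$$

**Repeated primes.** By (8),
$$\mathbb E\big[f(p_1\cdots p_t)\mathbf 1_{p_1=p_2}\big]=\frac A{|\mathcal P|}\sum_\chi\int_{\mathbb R}\widehat\psi(\Delta\tau)X^{-i\tau}F(\chi^2,2\tau)F(\chi,\tau)^{t-2}\,d\tau.$$
The major arcs have measure $2g\tau_0$. By Lemma 8 and (9), the right side is therefore $O(Ag/|\mathcal P|)$. Summing over pairs of indices, the tuples with a repeated prime contribute
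$$O(Agt^2/|\mathcal P|)=o(Ag/\sqrt t)$$
to (10). So the tuples of distinct primes contribute at least $A/\sqrt t$.

**The count.** Each squarefree product of $t$ primes of $\mathcal P$ occurs with probability $t!/|\mathcal P|^t$. By (1) and (6), the number of such products in the support of $f$ is
$$\gg\frac A{\sqrt t}\cdot\frac{|\mathcal P|^t}{t!}\gg\frac H{XM\sqrt t}\Big(\frac{|\mathcal P|}t\Big)^t=HX^{-\delta+o(1)}.$$
This exceeds $HX^{-\varepsilon}$ for large $X$. ∎

## 4. Proof of Theorem 1

Take $\delta$ and $x$ as in Proposition 4. Let $\mathcal P_1$ be the set of primes $p\in(2x,5x]$ for which $p-1$ has no prime factor above $x^{\delta/2}$. By Theorem B, $|\mathcal P_1|\ge x^{1-o(1)}$.

Let $M=\operatorname{lcm}\{p-1:p\in\mathcal P_1\}$. Every prime dividing $M$ is at most $x^{\delta/2}$, and every prime power dividing $M$ is at most $5x$. Thus no member of $\mathcal P_1$ divides $M$, and
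$$\log M\le x^{\delta/2}\log(5x)=o(\log X).$$

For large $x$, no member of $\mathcal P_1$ divides an element of $\mathcal B$. As $p$ ranges over $\mathcal P_1$, the vector $(\nu(\operatorname{ord}_pb))_{b\in\mathcal B}$ takes $O_{\mathcal B}((\log x)^{|\mathcal B|})$ values. It is therefore constant on some subset $\mathcal P_0$ of size $x^{1-o(1)}$.

Proposition 4 gives at least $HX^{-\varepsilon}$ squarefree integers $n\in(X,X+H]$ that are $1\bmod M$ and are composed of primes from $\mathcal P_0$. Each is composite, since $n>X>5x$. For every prime $p\mid n$ we have $p-1\mid M\mid n-1$, so $n$ is a Carmichael number. By Lemma 3, it is a strong pseudoprime to every base in $\mathcal B$. ∎

## 5. Proof of Theorem 2

We use three classical results.

**(I)** [AGP1, Theorem 2.1] There is an absolute constant $D_0$ with the following property. For large $x$ there is a set $\mathcal E(x)$ of at most $D_0$ integers, each exceeding $\log x$, such that
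$$\pi(z;m,a)\ge\frac{\pi(z)}{2\varphi(m)}$$
whenever $x^{9/10}\le z\le x$, $m\le x^{1/5}$, $(a,m)=1$, and no member of $\mathcal E(x)$ divides $m$.

**(II)** [APR, Proposition 10] There is an absolute constant $c>0$ such that, for every large $Y$, some integer $\lambda\le Y$ is divisible by $q-1$ for at least $\exp(c\log Y/\log_2Y)$ primes $q$.

**(III)** (van Emde Boas and Kruyswijk; see [AGP1, Theorem 1.1]) In a finite abelian group $U$ of exponent at most $\lambda$, every sequence of at least $\lambda(1+\log|U|)$ elements has a nonempty subsequence with product 1.

We will find primes $p=dk+1$, with $d\mid L$, that all have the same Legendre symbol $(\ell/p)$ for each prime $\ell\le y$. For most $\ell$ it suffices to require $\ell\mid k$. This is not allowed when $\ell\mid L$, because $k$ must be coprime to $L$. Pigeonholing on those symbols would cost a factor $2^{\omega(L)}$, which is the total number of divisors $d$. Wright's count removes this obstacle and lets us take $L$ very small.

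**Step 1: the moduli.** Let $y$ be large, and put
$$x=e^{20y},\qquad r=\lceil10\log y\rceil,\qquad Y=\exp(C_2\log r\log_2r).$$
Here $C_2$ is an absolute constant, large enough that (II) gives some $\lambda\le Y$ and at least $r^2$ primes $q$ with $q-1\mid\lambda$. Note that $Y=(\log y)^{O(\log_3y)}=y^{o(1)}$.

From each member of $\mathcal E(x)$ that is not a power of 2, choose one odd prime factor. Let $\mathcal S$ be the set of chosen primes, so that $|\mathcal S|\le D_0$.

Let $L$ be a product of $r$ distinct primes $q\ge5$ with $q\notin\mathcal S$ and $q-1\mid\lambda$. Then $\log L\le r\log(Y+1)=y^{o(1)}$.

Let $W$ be the product of the odd primes $\ell\le y$ with $\ell\nmid L$ and $\ell\notin\mathcal S$. Only $O(\log y)$ primes are omitted, so $y<W\le4^y$.

For each $d\mid L$ we have $8WLd\le x^{1/5}$. No member of $\mathcal E(x)$ divides $8WLd$, because each member either has a prime factor in $\mathcal S$ or is a power of 2 greater than 8.

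**Step 2: Wright's count.** For $d\mid L$, call an integer $k$ *$d$-admissible* if
$$dk\equiv2\pmod8,\qquad W\mid k,\qquad(k,L)=1,\qquad\Big(\frac{dk+1}q\Big)=1\ \text{ for all primes }q\mid L.$$
If $q\mid d$, these conditions allow $q-1$ classes of $k$ modulo $q$. If $q\mid L/d$, they say that $dk+1$ is a nonzero square other than 1 modulo $q$, which allows $(q-3)/2$ classes. So the $d$-admissible integers form
$$R(d)=\prod_{q\mid d}(q-1)\prod_{q\mid L/d}\frac{q-3}2$$
classes modulo $8WL$. The corresponding numbers $dk+1$ form $R(d)$ distinct reduced classes modulo $8WLd$.

Put $K=x/L$ and apply (I) with $z=dK\in[x^{9/10},x]$. We have $\varphi(8WLd)=4d\varphi(W)\varphi(L)$ and $\pi(z)\ge z/\log x$. Hence the number of $d$-admissible $k$ with $1\le k\le K$ and $dk+1$ prime is at least
$$\frac KW\cdot\frac{R(d)}{8\varphi(L)\log x}.$$
Since every $q\mid L$ is at least 5,
$$\sum_{d\mid L}\frac{R(d)}{\varphi(L)}=\prod_{q\mid L}\Big(1+\frac{q-3}{2(q-1)}\Big)\ge\Big(\frac54\Big)^r\ge y^2.$$
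There are at most $K/W$ positive multiples of $W$ up to $K$. So there is a single $k$ such that, for at least $y^2/(8\log x)=y/160$ divisors $d$ of $L$, the integer $k$ is $d$-admissible and $dk+1$ is prime.

Fix this $k$ and discard $d=L$ if it occurs. Each remaining prime $p=dk+1$ satisfies $y<W<p\le x$. It is coprime to $L$, and $p\not\equiv1\pmod L$ because $(k,L)=1$.

**Step 3: the Legendre symbols.** Each of these primes is $3\bmod8$, so $(2/p)=-1$.

Let $\ell\le y$ be an odd prime outside $\mathcal S$. Then $\ell\mid WL$, so $(p/\ell)=1$. Quadratic reciprocity gives $(\ell/p)=(-1)^{(\ell-1)/2}$, which does not depend on $p$.

Finally, pigeonhole on the symbols $(\ell/p)$ for the primes $\ell\le y$ in $\mathcal S$. This leaves a set $\mathcal R$ of at least $2^{-D_0}(y/160-1)$ primes. For each positive integer $b\le y$, the symbol $(b/p)$ is nonzero and is the same for all $p\in\mathcal R$.

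**Step 4: a short product.** Put
$$N=\lceil\lambda(1+\log L)\rceil\le(\log y)^{O(\log_3y)}.$$
For large $y$ we have $N\le|\mathcal R|$. The exponent of $(\mathbb Z/L\mathbb Z)^\times$ divides $\lambda$. Applying (III) to any $N$ primes of $\mathcal R$ gives a nonempty product $n\equiv1\pmod L$ of at most $N$ distinct primes of $\mathcal R$. It is composite, because no member of $\mathcal R$ is $1\bmod L$.

Also $n\equiv1\pmod k$ and $(k,L)=1$. Hence $p-1\mid kL\mid n-1$ for each prime $p\mid n$, and $n$ is a Carmichael number. By Step 3 and Lemma 3, $w(n)>y$. Moreover,
$$\log n\le N\log x\le y(\log y)^{C_0\log_3y}$$
for an absolute constant $C_0$.

Given a large $X$, take $y=\log X/(\log_2X)^{C_0\log_4X}$. Since $y\le\log X$, the last display gives $n\le X$. As $y\to\infty$ with $X$, infinitely many distinct $n$ arise. ∎
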